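\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\pp}{{\mathbb P}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}

\begin{document}

\title{Murphy's law fails for curves and sheaves on $\pp^3$\\ in every positive characteristic}
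\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace*{-0.5in}
\begin{abstract}
\noindent
Let $k$ be an algebraically closed field. We show that the deformation space of any curve or coherent sheaf on $\pp^3_k$ is, up to a smooth factor, the intersection of a smooth logarithmic Lagrangian in a torus with a coisotropic subtorus. If $k$ has characteristic $p>0$, this forces a congruence on every local equation: its $p$-derivation lies, modulo $p$-th powers, in the ideal generated by its derivatives of order less than $p$. We give explicit singularities which violate the congruence, among them cones over smooth hypersurfaces of degree $p^2$. They occur neither on a Hilbert scheme of $\pp^3_k$ nor on a moduli scheme of stable sheaves on $\pp^3_k$, not even up to retraction. Hence Vakil's question whether Murphy's law holds for space curves has a negative answer over every algebraically closed field of positive characteristic, and so has the corresponding question for stable reflexive sheaves of rank~$2$.
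\end{abstract}

\section{Introduction and Main Results}

Let $k$ be an algebraically closed field and let $\sF$ be a reflexive sheaf of rank $2$ on $\pp^3=\pp^3_k$. A section of $\sF$ which vanishes along a curve $C$ gives an exact sequence
\begin{equation}\label{serre}
0\to\sO_{\pp^3}\to\sF\to\sI_C(c_1)\to0 .
\end{equation}
Kleppe \cite{Kl} proved that if $H^1(\sF)=H^1(\sF(-4))=0$, then the deformation space of $\sF$ and the Hilbert scheme at $(C)$ have the same singularity up to smooth factors. He used this to determine the obstructed sheaves whose deficiency module has diameter one, and to find non-reduced components of the moduli schemes ${\rm M}_{\pp^3}(c_1,c_2,c_3)$ of stable reflexive sheaves of rank $2$. Since Mumford's example \cite{Mu} many singular points of these Hilbert and moduli schemes have been found, see for instance \cite{Kl0}, \cite{MN}, \cite{Na}. This paper is about the question of which singularities are possible.

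We say that a complete local $k$-algebra $A$ {\it occurs} on a $k$-scheme $M$ if
$$A[[s_1,\dots,s_a]]\simeq\widehat\sO_{M,x}[[t_1,\dots,t_b]]$$
for some closed point $x$ and some $a,b\ge0$. It {\it occurs up to retraction} if the identity of $A$ factors through a ring $\widehat\sO_{M,x}[[t_1,\dots,t_b]]$, which is a weaker requirement. A class of moduli schemes satisfies {\it Murphy's law over $k$} if every singularity of finite type defined over the prime field occurs on one of them.

Vakil \cite{Va} proved Murphy's law, even over ${\mathbb Z}$, for the Hilbert schemes of surfaces in $\pp^4$, for those of smooth curves in $\pp^r$ with $r$ varying, and for many other moduli spaces. In \cite[\S2]{Va} he asked whether it holds for curves in $\pp^3$ and for points on a smooth threefold. Jelisiejew \cite{Je} proved it up to retraction for points in ${\mathbb A}^{16}$. Our main result is that on $\pp^3$ both forms of the law fail in positive characteristic.

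\begin{theorem}\label{main}
Suppose $k$ has characteristic $p>0$. Put $n=2p^3-1$ and let $e$ be the elementary symmetric polynomial of degree $p^2$ in $x_1,\dots,x_n$. Let $A$ be one of the following rings:
\begin{itemize}
\item[{\rm(a)}] the hypersurface ring $k[[x_1,\dots,x_n]]/(e)$;
\item[{\rm(b)}] the ring $k[[x_1,\dots,x_n]]/(e+h)$, where $h$ is any form of degree $p^2$ in the ideal $(x_1^{p+1},\dots,x_n^{p+1})$; for general $h$ this is the vertex of the cone over a smooth hypersurface;
\item[{\rm(c)}] the artinian ring $k[x_1,\dots,x_n]/(e,x_1^2,\dots,x_n^2)$.
\end{itemize}
Then $A$ does not occur, not even up to retraction, on
\begin{itemize}
\item[{\rm(i)}] any Hilbert scheme of $\pp^3$;
\item[{\rm(ii)}] any moduli scheme of stable sheaves on $\pp^3$, in particular ${\rm M}_{\pp^3}(c_1,c_2,c_3)$;
\item[{\rm(iii)}] a versal deformation space of any coherent sheaf on $\pp^3$;
\item[{\rm(iv)}] any Hilbert scheme of points on a smooth quasi-projective threefold, or any scheme of triples of commuting matrices.
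\end{itemize}
\end{theorem}

The Hilbert schemes of $\pp^1$ and $\pp^2$ are smooth. Together with Vakil's theorem we therefore get that $r=4$ is the least integer for which the Hilbert schemes of $\pp^r_k$ satisfy Murphy's law over $k$. Note that Theorem~\ref{main} concerns the $k$-schemes themselves. No deformation to mixed characteristic is involved.

The theorem comes from a condition which all local equations of these schemes satisfy. Let $W$ be the ring of Witt vectors of $k$. Let $\varphi$ be the endomorphism of $W[[x_1,\dots,x_n]]$ which is the Frobenius on $W$ and sends $x_i$ to $x_i^p$. For $F\in k[[x_1,\dots,x_n]]$ choose a lift $\widetilde F$ and put
\begin{equation}\label{delta}
\delta(F)=\frac{\varphi(\widetilde F)-\widetilde F^{\,p}}{p}\ \bmod p .
\end{equation}
Another lift changes $\delta(F)$ by a $p$-th power.

\begin{definition}\label{frobdef}
A complete local $k$-algebra $(R,\fm)$ satisfies the {\rm Frobenius condition} if for all $n$, all $F\in k[[x_1,\dots,x_n]]$ and all $a=(a_1,\dots,a_n)$ with $a_i\in\fm$ and $F(a)=0$, we have
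$$\delta(F)(a)\ \in\ \sum_{|\mu|\le p-1}R\cdot(\partial^\mu F)(a)\ +\ R^p .$$
Here $\partial^\mu$ is the ordinary partial derivative with multi-index $\mu$, and $R^p$ is the subring of $p$-th powers.
\end{definition}

\begin{theorem}\label{frob}
Suppose $k$ has characteristic $p>0$. Every ring which occurs up to retraction on one of the spaces {\rm(i)--(iv)} satisfies the Frobenius condition.
\end{theorem}

We deduce Theorem~\ref{frob} from a description of the local rings which holds in any characteristic.

\begin{definition}\label{logdef}
A {\rm logarithmic presentation} of $R$ is an isomorphism
$$R\simeq P/(u_1-1,\dots,u_r-1),\qquad P=k[[z_1,\dots,z_N]],\quad 0\le r\le N,$$
where $u_1,v_1,\dots,u_N,v_N$ are units of $P$ such that
\begin{itemize}
\item[{\rm(L1)}] $\sum_{i=1}^N\dlog u_i\wedge\dlog v_i=0$ in $\Omega^2_P$, and
\item[{\rm(L2)}] the $2N$ forms $\dlog u_i$, $\dlog v_i$ generate $\Omega^1_P$.
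\end{itemize}
\end{definition}

In geometric terms, the units embed ${\rm Spf}\,P$ as a smooth Lagrangian germ in ${\mathbb G}_m^{2N}$, and ${\rm Spf}\,R$ is its intersection with the subtorus $u_1=\dots=u_r=1$.

\begin{theorem}\label{structure}
Let $k$ have arbitrary characteristic. Every coherent sheaf on $\pp^3$ has a versal deformation ring which admits a logarithmic presentation.
\end{theorem}

For the ideal sheaf of a smooth curve we construct the presentation in Section~2 from the three affine coordinate functions on the curve. Condition (L1) is then the reciprocity law for their Milnor symbol. In Section~3 we pass to arbitrary sheaves by the argument which Kleppe \cite{Kl} gave for \eqref{serre}. Theorem~\ref{frob} is proved in Section~4 and Theorem~\ref{main} in Section~5.

Several of the ideas have a history. That moduli of curves and bundles on a Fano threefold give Lagrangians in moduli spaces on an anticanonical surface goes back to Tyurin, see \cite{Be}, \cite{IM}. The Hilbert scheme of points on a threefold is locally a critical locus \cite{BF}. These facts put no restriction on retracts (Remark~\ref{additive}). What we use in addition is that for the coordinate tetrahedron the symplectic form comes from $K_2$. The model for this is the $K_2$-condition on character varieties of $3$-manifolds \cite{CCGLS}, and the effect of Frobenius on potentials of this kind is studied in \cite{SVW}. The operator $\delta$ is the usual $p$-derivation \cite{Bu}. Definition~\ref{frobdef} should be compared with the criterion for lifting Frobenius modulo $p^2$ in \cite{Zd}, in which the $p$-th powers of the first derivatives appear in place of all derivatives of order less than $p$.

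We do not decide whether Murphy's law holds for space curves in characteristic zero. Remark~\ref{additive} explains why the present method gives no obstruction there.

\subsection{Notations and terminology}
Complete local $k$-algebras are noetherian with residue field $k$, and homomorphisms between them are local. We call $A$ a {\it retract} of $R$ if the identity of $A$ factors through $R$. For $P=k[[z_1,\dots,z_N]]$ we let $\Omega_P^1=\bigoplus P\,dz_l$ and $\Omega^2_P=\wedge^2\Omega^1_P$, and we put $\dlog u=du/u$. Derivations of $P$ are $k$-linear and continuous. In characteristic $p$ the kernel of $d\colon P\to\Omega^1_P$ is $P^p$.

The letters $S,S'$ denote local artinian $k$-algebras. A surjection $S'\to S$ is {\it small} if its kernel is killed by the maximal ideal of $S'$. Deformations are flat.

Let $\sF$ be a coherent sheaf on $\pp^3$ and let $\sF_R$ be a formal deformation of $\sF$ over $R$. It is {\it versal} if it has the following property. Given a small surjection $S'\to S$, a map $R\to S$, a deformation $\sF'$ over $S'$ and an isomorphism $\sF'\otimes S\simeq\sF_R\otimes S$, the map lifts to $R\to S'$ in such a way that the isomorphism lifts to $\sF'\simeq\sF_R\otimes S'$. We then call $R$ a {\it versal ring} of $\sF$. Versal rings exist, and each of them is a power series ring over the hull of the local deformation functor of $\sF$ (\cite{Sc}, \cite{Ri}). If $\sF$ is stable, the hull is the completed local ring of the moduli scheme (\cite[Thm.~4.5.1]{HL}).

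\section{The scheme structure at a smooth curve}

In this section and the next the characteristic is arbitrary.

\begin{theorem}\label{curve}
Let $C\subset\pp^3$ be a smooth connected curve of degree $d$ and genus $g$. Then the ring $\widehat\sO_{\Hilb(\pp^3),(C)}[[t_1,\dots,t_{3g}]]$ has a logarithmic presentation with $N=4d+6g$ and $r=3g$.
\end{theorem}

The idea is to let each affine coordinate function on $C$ acquire $g$ new zeros and $g$ new poles. This removes all obstructions, and the Hilbert scheme is the locus where the new zeros and poles cancel.

We need the reciprocity law of Suslin (\cite{Su}, see also \cite[\S7.4]{GS}). If $X$ is a smooth projective curve over a field $K$ and $\gamma$ lies in the Milnor group $K_3^M(K(X))$, then
\begin{equation}\label{recip}
\sum_{Q}{\rm N}_{K(Q)/K}\,\partial_Q(\gamma)=0\quad\text{in }K_2^M(K),
\end{equation}
where $Q$ runs through the closed points of $X$. The tame symbol satisfies $\partial_Q\{c,a,b\}={\rm ord}_Q(c)\,\{a(Q),b(Q)\}$ whenever $a$ and $b$ are units at $Q$.

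\begin{proof}[Proof (of Theorem~\ref{curve})]
Choose coordinates $X_0,\dots,X_3$ such that the divisors $\Gamma_i=C\cap\{X_i=0\}$ are reduced and pairwise disjoint, and put $\Gamma=\Gamma_0+\dots+\Gamma_3$. Let $y_i=X_i/X_0$ for $i=1,2,3$. In expressions such as $y_{i+1}$ the index is read cyclically in $\{1,2,3\}$. On $C$ we have $\dv y_i=\Gamma_i-\Gamma_0$, and $dy_i\neq0$ because $y_i$ has a simple zero.

For $i=1,2,3$ choose a set $T_i$ of $g$ general points of $C$. Then the $T_i$ are disjoint from each other and from $\Gamma$, and
\begin{equation}\label{general}
H^0(\omega_C(-T_i))=0,\qquad dy_{i+1}|_C\ \text{ has no zero on }T_i .
\end{equation}
Put $T=T_1\cup T_2\cup T_3$.

\medskip
{\it The ring $P$.} The curve $C$ with the $4d+3g$ marked points of $\Gamma\cup T$ has no infinitesimal automorphisms. Its universal deformation is a smooth projective curve $\sC$ over a power series ring $P_0$ in $(3g-3)+4d+3g$ variables. We use the same letters for the points of $\Gamma$ and the marked sections through them. The marked section through $Q\in T$ is denoted by $Q^-$, and $T_i^-=\sum_{Q\in T_i}Q^-$.

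Let $\sM_i=\sO_{\sC}(\Gamma_0-\Gamma_i+T_i^-)$. The function $y_i$ is a section of $\sM_i|_C$ with zero scheme $T_i$. By \eqref{general} and Riemann--Roch, $h^1(\sM_i|_C)=0$ and $h^0(\sM_i|_C)=1$. So $H^0(\sC,\sM_i)$ is free of rank one over $P_0$, and its formation commutes with base change. Choose a generator $\widetilde y_i$ which lifts $y_i$, and put
$$P=P_0[[s_1,s_2,s_3]],\qquad Y_i=(1+s_i)\,\widetilde y_i .$$
Then $P$ is a power series ring in $N=4d+6g$ variables. It prorepresents the functor of deformations of the marked curve together with lifts of the three sections $y_i$.

The zero scheme of the section $Y_i$ on $\sC_P$ is finite and flat over $P$ with reduced closed fibre $T_i$. It is therefore a disjoint union of sections $Q^+$, $Q\in T_i$. As a rational function on $\sC_P$, $Y_i$ has divisor
\begin{equation}\label{divisor}
\dv Y_i=\Gamma_i-\Gamma_0+\sum_{Q\in T_i}(Q^+-Q^-).
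\end{equation}

\medskip
{\it The units.} We attach one pair $(u,v)$ to each point of $\Gamma$ and two pairs to each point of $T$. For $Q\in T_i$ write $a^\pm=Y_{i+1}(Q^\pm)$ and $b^\pm=Y_{i+2}(Q^\pm)$. The pairs are
$$
\begin{array}{ll}
\bigl(Y_{i+1}(Q),\ Y_{i+2}(Q)\bigr)&\text{for }Q\in\Gamma_i,\ i=1,2,3,\\[1mm]
\bigl((Y_3/Y_1)(Q),\ (Y_2/Y_1)(Q)\bigr)&\text{for }Q\in\Gamma_0,\\[1mm]
(a^+/a^-,\ b^+)\ \text{ and }\ (a^-,\ b^+/b^-)&\text{for }Q\in T .
\end{array}
$$
By \eqref{divisor} these are $N$ pairs of units of $P$. We number them so that the $r=3g$ pairs $(a^+/a^-,b^+)$ come first, and we put $I=(u_1-1,\dots,u_r-1)$.

\medskip
{\it The ring $P/I$.} Consider a map $P\to S$. By \eqref{general} the function $Y_{i+1}$ is \'etale on $\sC_S$ at $Q\in T_i$. So $a^+=a^-$ in $S$ if and only if $Q^+=Q^-$ over $S$. Thus the map kills $I$ if and only if $\dv Y_i=\Gamma_i-\Gamma_0$ on $\sC_S$ for $i=1,2,3$.

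In that case $1,Y_1,Y_2,Y_3$ are sections of $\sO(\Gamma_0)$ which lift $X_0,\dots,X_3$, and they embed $\sC_S$ in $\pp^3_S$. Conversely, let $C_S\subset\pp^3_S$ be a deformation of $C$ with sections through the points of $T$. Its intersections with the coordinate planes give the remaining marked sections, and we put $Y_i=X_i/X_0$. These constructions are inverse to each other. Hence $P/I$ prorepresents the functor of embedded deformations of $C$ with sections through the $3g$ points of $T$. Since $C$ is smooth,
$$P/I\simeq\widehat\sO_{\Hilb(\pp^3),(C)}[[t_1,\dots,t_{3g}]].$$

\medskip
{\it Proof of {\rm(L1)}.} Let $K$ be the fraction field of $P$. We apply \eqref{recip} to the curve $\sC_K$ and the symbol $\gamma=\{Y_1,Y_2,Y_3\}$. By \eqref{divisor} only $K$-rational points contribute. The symbol is invariant under cyclic permutations. So a point of $\Gamma_i$ with $i\ge1$ contributes the symbol $\{u,v\}$ of its pair, and the points $Q^+,Q^-$ together contribute
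$$\{a^+,b^+\}-\{a^-,b^-\}=\{a^+/a^-,\,b^+\}+\{a^-,\,b^+/b^-\}.$$
Since $\{Y_1,-Y_1\}=0$, we also have $\gamma=\{Y_1,-Y_2/Y_1,-Y_3/Y_1\}$. As $Y_1$ has simple poles on $\Gamma_0$, a point of $\Gamma_0$ with pair $(u,v)$ contributes $-\{-v,-u\}=\{-u,-v\}$. Now apply the homomorphism
$$K_2^M(K)\to\Omega^2_P\otimes_PK,\qquad\{u,v\}\mapsto\dlog u\wedge\dlog v .$$
Since $\Omega^2_P$ is free, we get (L1).

\medskip
{\it Proof of {\rm(L2)}.} By Nakayama's lemma it suffices to show that a tangent vector $P\to k[\epsilon]$ is zero if it maps all $u_j$ and $v_j$ to constants. Such a vector kills $I$. It therefore consists of a section $\nu\in H^0(\sN_C)$ of the normal bundle and, for each $Q\in\Gamma\cup T$, a vector $\dot Q\in T_Q\pp^3$ which maps to $\nu(Q)$.

If $Q\in\Gamma$, the point moves inside a coordinate plane, and its pair $(u,v)$ is a system of coordinates on the torus of that plane. Hence $\dot Q=0$, and $\nu$ vanishes on $\Gamma$. If $Q\in T_i$, then $a^-$ and $b^+$ are constant, so
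\begin{equation}\label{vertical}
dy_{i+1}(\dot Q)=dy_{i+2}(\dot Q)=0 .
\end{equation}
This means that $\dot Q$ is a multiple of the value at $Q$ of the global vector field $D_i=y_i\,\partial/\partial y_i$ on $\pp^3$.

By adjunction $\wedge^2\sN_C\simeq\omega_C(4)\simeq\omega_C(\Gamma)$. Denote the image of $D_i$ in $H^0(\sN_C)$ by the same letter. We have shown that
$$\nu\wedge D_i\in H^0\bigl(\wedge^2\sN_C(-\Gamma-T_i)\bigr)\simeq H^0(\omega_C(-T_i))=0 .$$
The sections $D_1,D_2,D_3$ generate $\sN_C$ outside $\Gamma$, so $\nu=0$. Then each $\dot Q$, $Q\in T$, is tangent to $C$, and \eqref{general} and \eqref{vertical} give $\dot Q=0$. This proves (L2) and the theorem.
\end{proof}

\begin{remark}
The presentation gives $\dim_{(C)}\Hilb(\pp^3)\ge N-r-3g=4d$, which is the classical lower bound.
\end{remark}

\section{From smooth curves to arbitrary sheaves}

We need two comparison results of a standard kind. Part (b) of the first is the argument of \cite[Thm.~1]{Kl}, applied to several sections.

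\begin{lemma}\label{compare}
Let $\sF$ be a coherent sheaf on $\pp^3$ with versal ring $R$. Let $\sL=\sO_{\pp^3}(-m)^a$, where $H^i(\sF(m))=0$ for $i>0$ and $H^1(\sF(m-4))=0$, and let $\sigma\colon\sL\to\sF$ be a map. Then there is a power series ring $R'$ over $R$ such that
\begin{itemize}
\item[{\rm(a)}] if $\sigma$ is surjective, $R'$ is a versal ring of its kernel $\sK$;
\item[{\rm(b)}] if $\sigma$ is injective, $R'$ is a versal ring of its cokernel $\sG$.
\end{itemize}
\end{lemma}

\begin{proof}
For a map $R\to S$ put $\sF_S=\sF_R\otimes S$. The module $\Hom(\sL_S,\sF_S)$ is free, and its formation commutes with base change. So the pairs consisting of a map $R\to S$ and a lift $\sigma_S$ of $\sigma$ are prorepresented by a power series ring $R'$ over $R$. The kernel $\sK_S$ of $\sigma_S$ in case (a), and its cokernel $\sG_S$ in case (b), are flat over $S$ and commute with base change. Let $S'\to S$ be a small surjection with kernel ${\mathfrak a}$.

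(a) Let $\sK'$ be a deformation of $\sK_S$ over $S'$. The obstruction to lifting $\sK_S\to\sL_S$ to a map $\sK'\to\sL_{S'}$ lies in $\Ext^1(\sK,\sL)\otimes{\mathfrak a}$. This group vanishes, because
$$\Ext^1(\sK,\sO(-m))^\vee\simeq H^2(\sK(m-4))\simeq H^1(\sF(m-4))=0 .$$
The lifted map is injective, and its cokernel $\sF'$ is a deformation of $\sF_S$.

(b) Let $\sG'$ be a deformation of $\sG_S$ over $S'$. The obstruction to lifting the class of $\sF_S$ from $\Ext^1(\sG_S,\sL_S)$ to $\Ext^1(\sG',\sL_{S'})$ lies in $\Ext^2(\sG,\sL)\otimes{\mathfrak a}$. This group vanishes, because
$$\Ext^2(\sG,\sO(-m))^\vee\simeq H^1(\sG(m-4))\simeq H^1(\sF(m-4))=0 .$$
The middle term $\sF'$ of the lifted extension is a deformation of $\sF_S$.

In both cases we have obtained $\sF'$ together with a lift $\sL_{S'}\to\sF'$ of $\sigma_S$ which has the prescribed kernel or cokernel. By the versality of $R$ this pair comes from a map $R'\to S'$ lifting the given one.
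\end{proof}

\begin{lemma}\label{ideal}
Let $X\ne\pp^3$ be a closed subscheme of $\pp^3$. Then $\widehat\sO_{\Hilb(\pp^3),(X)}$ is a versal ring of $\sI_X$.
\end{lemma}

\begin{proof}
Let $X_S\subset\pp^3_S$ be a deformation of $X$, and let $\sI'$ be a deformation of $\sI_{X_S}$ over $S'$. It is enough to lift the inclusion of $\sI_{X_S}$ to a map $\sI'\to\sO_{\pp^3_{S'}}$, since any lift is injective with flat cokernel.

The sheaf $\sI_X$ is invertible on an open set $U$ whose complement has codimension at least $2$. Being flat over $S'$, the sheaf $\sI'$ has a finite locally free resolution. So it has a determinant \cite{KM}, which agrees with $\sI'$ on $U$. Since $H^1(\sO_{\pp^3})=0$, this determinant is $\sO_{\pp^3_{S'}}(-c)$ for some integer $c$. Sections of locally free sheaves on $\pp^3_{S'}$ extend uniquely across the complement of $U$. Hence
$$\Hom(\sI',\sO_{\pp^3_{S'}})=H^0(U_{S'},\sO(c))=H^0(\pp^3,\sO(c))\otimes_kS' .$$
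The same formula holds over $S$, compatibly with reduction, so every map lifts.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{structure})]
If $R$ has a logarithmic presentation, so has $R[[t]]$: add the pair $(u_{N+1},v_{N+1})=(1,1+t)$. Any two versal rings of a sheaf become isomorphic after adjoining variables. By Lemma~\ref{compare} we may therefore replace $\sF$ by $\sK$ or by $\sG$.

Applying Lemma~\ref{compare}(a) three times, each time with $m\gg0$, we reduce to a locally free sheaf $\sE$. If its rank is at most one, it is rigid, and $k$ is a versal ring. Suppose its rank is $a+1\ge2$, and let $\sigma\colon\sO(-m)^a\to\sE$ be general, with $m\gg0$. The sections of $\sE(m)$ generate its $1$-jets at every point. So in any characteristic $\sigma$ is injective and drops rank along a smooth curve $C$, possibly empty \cite{Kn}. Its cokernel is $\sI_C(c)$ with $c=c_1(\sE)+am$.

If $C$ is empty, the cokernel is rigid. Otherwise $C$ is connected, because $H^1(\sI_C)\simeq H^1(\sE(-c))=0$ for $m\gg0$. We conclude by Lemma~\ref{compare}(b), Lemma~\ref{ideal} and Theorem~\ref{curve}.
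\end{proof}

\section{A Frobenius condition on the local equations}

From now on $k$ has characteristic $p>0$. The aim of this section is the following result, from which Theorem~\ref{frob} will follow.

\begin{theorem}\label{logfrob}
A ring with a logarithmic presentation satisfies the Frobenius condition.
\end{theorem}

Let $P=k[[z_1,\dots,z_N]]$, and define $\delta$ on $P$ by \eqref{delta} with respect to the variables $z_l$. Define an additive map $\zeta\colon\Omega_P^1\to\Omega_P^1$ by
$$\zeta\Bigl(\sum b_l\,dz_l\Bigr)=\sum b_l^p\,z_l^{p-1}dz_l .$$
It satisfies $\zeta(b\,\eta)=b^p\zeta(\eta)$. Differentiating \eqref{delta} gives
\begin{equation}\label{ddelta}
d\,\delta(f)=\zeta(df)-f^{p-1}df ,
\end{equation}
and this determines $\delta(f)$ modulo $P^p$. For a unit $u$ it can be written as
\begin{equation}\label{zetalog}
\zeta(\dlog u)=\dlog u+d\bigl(\delta(u)/u^p\bigr).
\end{equation}

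\begin{lemma}\label{chain}
Let $f=F(a_1,\dots,a_n)$ with $a_i\in P$, where either $F$ is a polynomial, or $F$ is a power series and the $a_i$ are non-units. Then
$$\delta(f)\equiv\delta(F)(a)+\sum_i(\partial_iF)(a)^p\,\delta(a_i)\pmod{P^p}.$$
\end{lemma}

\begin{proof}
Put $F_i=(\partial_iF)(a)$. By \eqref{ddelta}, applied to $F$ and to the $a_i$, the differential of the right hand side is
$$\sum_iF_i^pa_i^{p-1}da_i-f^{p-1}df+\sum_iF_i^p\bigl(\zeta(da_i)-a_i^{p-1}da_i\bigr)=\zeta(df)-f^{p-1}df .$$
This is $d\,\delta(f)$.
\end{proof}

The next identity is where we use that the symplectic form is logarithmic.

\begin{proposition}\label{identity}
Let $u_i,v_i$ be units of $P$ which satisfy {\rm(L1)}, and let $\theta$ be a derivation of $P$. Put $\alpha_i=\theta(u_i)/u_i$, $\beta_i=\theta(v_i)/v_i$ and
$$\Phi=\sum_i\Bigl(\alpha_i^p\,\frac{\delta(v_i)}{v_i^p}-\beta_i^p\,\frac{\delta(u_i)}{u_i^p}\Bigr),\qquad
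\Psi=\sum_i\ \sum_{a+b=p-2}(-1)^a\,\theta^a(\alpha_i)\,\theta^b(\beta_i).$$
Then $\Phi+\Psi\in P^p$.
\end{proposition}

\begin{proof}
Contracting (L1) with $\theta$ gives
\begin{equation}\label{contract}
\sum_i(\alpha_i\dlog v_i-\beta_i\dlog u_i)=0 .
\end{equation}
We compute the forms
$$\xi=\sum_i(\alpha_i^p\dlog v_i-\beta_i^p\dlog u_i),\qquad
\xi'=\sum_i\bigl(\theta^{p-1}(\alpha_i)\dlog v_i-\theta^{p-1}(\beta_i)\dlog u_i\bigr).$$

First apply $\zeta$ to \eqref{contract}. By \eqref{zetalog}, and since $p$-th powers are constants for $d$, we get
$$\xi=-d\Phi .$$

Next apply $L^{p-1}$ to \eqref{contract}, where $L$ is the Lie derivative along $\theta$. For $j\ge1$ we have $L^j(\dlog u_i)=d\,\theta^{j-1}(\alpha_i)$ and $L^j(\dlog v_i)=d\,\theta^{j-1}(\beta_i)$. Moreover $\binom{p-1}{j}=(-1)^j$ in $k$. The Leibniz rule gives
$$\xi'+\sum_i\sum_{a+b=p-2}\Bigl((-1)^{b+1}\theta^a(\alpha_i)\,d\,\theta^b(\beta_i)-(-1)^{a+1}\theta^b(\beta_i)\,d\,\theta^a(\alpha_i)\Bigr)=0 .$$
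If $a+b=p-2$, then $(-1)^{b+1}=(-1)^a$ in $k$, also for $p=2$. Hence
$$\xi'=-d\Psi .$$

Finally, $\theta^p$ is again a derivation. For a unit $u$ and $\alpha=\theta(u)/u$ we have $u^{-1}\circ\theta\circ u=\theta+\alpha$ as operators on $P$. Jacobson's formula $(\theta+\alpha)^p=\theta^p+\theta^{p-1}(\alpha)+\alpha^p$, evaluated at $1$, gives
$$\theta^p(u)/u=\alpha^p+\theta^{p-1}(\alpha).$$
So contracting (L1) with $\theta^p$ gives $\xi+\xi'=0$. It follows that $d(\Phi+\Psi)=0$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{logfrob})]
Let $R=P/I$ with $I=(u_1-1,\dots,u_r-1)$ be a logarithmic presentation. For $f\in I$ and $j\ge1$ put
$$J_j=I+(\partial^\mu f:\ |\mu|\le j).$$
We {\it claim} that
\begin{equation}\label{claim}
\delta(f)\in J_{p-1}+P^p .
\end{equation}

Write $f=\sum_{i=1}^rh_i(u_i-1)$, and put $h_i=0$ for $i>r$. The form $\eta=\sum h_i\dlog u_i$ is congruent to $df$ modulo $I\,\Omega^1_P$. So $\eta\in J_1\Omega^1_P$. Consider the sequence
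\begin{equation}\label{lagr}
0\to{\rm Der}(P)\stackrel{\iota}{\longrightarrow}P^N\oplus P^N\stackrel{\pi}{\longrightarrow}\Omega^1_P\to0 ,
\end{equation}
where
$$\iota(\theta)=\bigl(\theta(u_i)/u_i,\ \theta(v_i)/v_i\bigr)_i,\qquad
\pi(\alpha,\beta)=\sum_i(\alpha_i\dlog v_i-\beta_i\dlog u_i).$$
It is a complex by (L1). By (L2), $\pi$ is surjective and $\iota$ is split injective. The three modules are free of ranks $N$, $2N$ and $N$, so \eqref{lagr} is exact.

Let $\rho$ be a $P$-linear section of $\pi$. Since $\pi(0,h)=-\eta$, there is a derivation $\theta$ with
$$(\alpha,\beta):=\iota(\theta)=(0,h)+\rho(\eta).$$
In particular
\begin{equation}\label{small}
\alpha_i\in J_1,\qquad\beta_i-h_i\in J_1\qquad\text{for all }i .
\end{equation}
We apply Proposition~\ref{identity} to this $\theta$.

We have $\theta(u_i-1)=u_i\alpha_i\in J_1$, so $\theta(I)\subset J_1$. Hence $\theta(J_j)\subset J_{j+1}$ for all $j\ge1$. It follows that $\theta^a(\alpha_i)\in J_{a+1}\subset J_{p-1}$ for $a\le p-2$. Thus $\Psi\in J_{p-1}$. By \eqref{small}, and since $u_i\equiv1$ modulo $I$ for $i\le r$, we have $\Phi\equiv-\sum_{i\le r}h_i^p\,\delta(u_i)$ modulo $J_1$. The proposition now gives
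\begin{equation}\label{almost}
\sum_{i\le r}h_i^p\,\delta(u_i)\in J_{p-1}+P^p .
\end{equation}

Consider the polynomial $G=\sum_{i\le r}H_i(U_i-1)$, so that $f=G(h,u)$. For the obvious lift of $G$, the polynomial $\delta(G)$ vanishes when all $U_i$ are set equal to $1$. So $\delta(G)(h,u)\in I$, and Lemma~\ref{chain} gives
$$\delta(f)\equiv\sum_{i\le r}h_i^p\,\delta(u_i)\pmod{I+P^p}.$$
Together with \eqref{almost} this proves the claim.

Now let $F$ and $a$ be as in Definition~\ref{frobdef}. Lift the $a_i$ to $P$, keeping the notation, and put $f=F(a)\in I$. Let $J\subset P$ be the ideal generated by $I$ and the $(\partial^\mu F)(a)$ with $|\mu|\le p-1$. The ordinary chain rule shows that $J_{p-1}\subset J$. Lemma~\ref{chain} shows that $\delta(F)(a)\equiv\delta(f)$ modulo $J+P^p$. By \eqref{claim} we get $\delta(F)(a)\in J+P^p$, as required.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{frob})]
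Let $R$ be a complete local ring of one of the spaces (i)--(iv). We first note that $R$ is a versal ring of some coherent sheaf on $\pp^3$. For (i) this is Lemma~\ref{ideal}, the case $X=\pp^3$ being trivial. For (ii) it was recalled in Section~1.1, and for (iii) it holds by definition. The deformations of a finite subscheme of a smooth threefold depend only on the completions of the threefold at the points of its support. So the Hilbert schemes in (iv) have the same complete local rings as Hilbert schemes of points in $\pp^3$. Finally, a deformation of three commuting matrices is the same as a deformation of the corresponding sheaf of finite length on ${\mathbb A}^3\subset\pp^3$ together with a lift of the standard basis of its sections. Since bases always lift, this deformation is versal.

By Theorem~\ref{structure}, the ring $R[[t_1,\dots,t_b]]$ has a logarithmic presentation for all large $b$. By Theorem~\ref{logfrob} it satisfies the Frobenius condition. A ring $A$ which occurs up to retraction is a retract of such a ring. The condition passes to retracts: transport the relation $F(a)=0$ from $A$ to the larger ring, and transport the conclusion back.
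\end{proof}

\begin{remark}\label{additive}
The Lagrangian property alone imposes no restriction. Let $Z\subset{\mathbb A}^n$ be defined by $f_1,\dots,f_r$, and put $w=\sum y_jf_j(x)$. The graph of $dw$ is a smooth Lagrangian in the cotangent bundle of ${\mathbb A}^{n+r}$. Its intersection with the linear coisotropic subspace on which the momenta of the $y_j$ vanish is $Z\times{\mathbb A}^r$. Moreover $Z$ is a retract of the critical locus of $w$.

In characteristic zero the exponential series turns this linear model into a logarithmic presentation. So in that case Theorem~\ref{structure} excludes no singularity type.
\end{remark}

\section{Singularities which do not occur}

Let $n=2p^3-1$ and $B=k[[x_1,\dots,x_n]]$, with maximal ideal $\fm$. Write $e_j$ for the elementary symmetric polynomial of degree $j$, so that $e=e_{p^2}$. Put
$${\mathfrak j}=(x_1^2,\dots,x_n^2)+\fm^{p^3+1}+(\partial^\mu e:\ |\mu|\le p-1).$$
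Note that $e$ itself lies in ${\mathfrak j}$.

\begin{proposition}\label{forbidden}
Let $f\in B$ be congruent to $e$ modulo $(x_1^{p+1},\dots,x_n^{p+1})+\fm^{p^3+p}$, and let ${\mathfrak b}$ be an ideal with $f\in{\mathfrak b}\subset{\mathfrak j}$. Then $B/{\mathfrak b}$ does not satisfy the Frobenius condition.
\end{proposition}

\begin{proof}
The derivatives of $f$ of order at most $p-1$ lie in ${\mathfrak j}$. Taking $F=f$ and $a_i=x_i$ in Definition~\ref{frobdef}, we see that it suffices to prove
$$\delta(f)\notin{\mathfrak j}+B^p .$$
For $G\in B$ let $\lambda(G)\in k$ be the sum of the coefficients of all squarefree monomials of degree $p^3$ in $G$. We show that $\lambda$ vanishes on ${\mathfrak j}+B^p$ but not on $\delta(f)$.

Clearly $\lambda$ vanishes on $B^p$, on $(x_1^2,\dots,x_n^2)$ and on $\fm^{p^3+1}$. The derivative $\partial^\mu e$ is zero unless $\mu$ is the indicator of a set $\Sigma\subset\{1,\dots,n\}$. In that case put $j=|\Sigma|\le p-1$. Then $\partial^\mu e$ is the sum of all squarefree monomials of degree $p^2-j$ in the variables outside $\Sigma$.

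We must evaluate $\lambda$ on the products of $\partial^\mu e$ with monomials. Only the squarefree monomials $x_\Theta=\prod_{l\in\Theta}x_l$ with $|\Theta|=p^3-p^2+j$ matter. Put $i=|\Sigma\setminus\Theta|$, so that $0\le i\le j$. Counting the subsets of size $p^2-j$ which avoid $\Theta\cup\Sigma$, we find
$$\lambda(x_\Theta\,\partial^\mu e)=\binom{n-|\Theta|-i}{p^2-j}=\binom{p^3+c}{p^2-j},\qquad c=p^2-1-i-j .$$
Since $i+j\le2p-2\le p^2-1$, we have $0\le c<p^2-j<p^3$. Hence the coefficient of $t^{p^2-j}$ in
$$(1+t)^{p^3+c}=(1+t^{p^3})(1+t)^c\in k[t]$$
is zero. This proves that $\lambda({\mathfrak j}+B^p)=0$.

To compute $\lambda(\delta(f))$, let ${\mathfrak q}\subset W[[x_1,\dots,x_n]]$ be the ideal generated by the $x_l^2$ and the monomials of degree $p^3+1$. The quotient by ${\mathfrak q}$ has no $p$-torsion. Choose the lift $\widetilde f$ congruent to $e_{p^2}$ modulo ${\mathfrak q}$. It has no constant term, so $\varphi(\widetilde f)\in{\mathfrak q}$. Moreover
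$$\widetilde f^{\,p}\equiv M\,e_{p^3}\pmod{\mathfrak q},\qquad M=\frac{(p^3)!}{\bigl((p^2)!\bigr)^p}.$$
The $p$-adic valuation of $M$ is $(p^2+p+1)-p(p+1)=1$. Therefore
$$\lambda(\delta(f))=-\frac Mp\binom{2p^3-1}{p^3}=-\frac Mp\ne0\quad\text{in }k ,$$
where we have used that $(1+t)^{2p^3-1}=(1+t^{p^3})(1+t)^{p^3-1}$ in $k[t]$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{main})]
Each of the rings (a), (b), (c) has the form $B/{\mathfrak b}$ of Proposition~\ref{forbidden}, with $f=e$ or $f=e+h$. By Theorem~\ref{frob} none of them occurs up to retraction on the spaces (i)--(iv).

It remains to show that $e+h$ defines a smooth hypersurface in $\pp^{n-1}$ for general $h$. Consider the linear system spanned by $e$ and the forms of degree $p^2$ in $(x_1^{p+1},\dots,x_n^{p+1})$. Since $p^2-1\ge p+1$, it contains all monomials $x_i^{p^2-1}x_j$. It is therefore very ample, and its general member is smooth by Bertini's theorem. In a general member the coefficient of $e$ is non-zero, and we may scale it to be~$1$.
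\end{proof}

\begin{example}
Let $p=2$, and let $\ell_1,\dots,\ell_{15}$ be general linear forms in $x_1,\dots,x_{15}$. Then
$$\sum_{a<b<c<d}x_ax_bx_cx_d+\sum_{i=1}^{15}x_i^3\,\ell_i=0$$
is a smooth quartic in $\pp^{14}$. No space curve and no stable reflexive sheaf of rank $2$ on $\pp^3$ has the cone over this quartic as its deformation space, up to smooth factors.
\end{example}

\begin{remark}
The obstruction depends only on a finite jet. By Proposition~\ref{forbidden}, the hypersurfaces {\rm(a)} and {\rm(b)} remain excluded after adding arbitrary terms of order at least $p^3+p$ to their equations. Every singularity which has one of them as a retract is excluded as well, for instance its product with an arbitrary singularity.
\end{remark}

\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}
\small

\bibitem{Be} A. Beauville. Vector bundles on Fano threefolds and K3 surfaces. arXiv:1906.03594.

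\bibitem{BF} K. Behrend, B. Fantechi. Symmetric obstruction theories and Hilbert schemes of points on threefolds. {\em Algebra Number Theory} 2 (2008), 313--345.

\bibitem{Bu} A. Buium. Differential characters of abelian varieties over $p$-adic fields. {\em Invent. Math.} 122 (1995), 309--340.

\bibitem{CCGLS} D. Cooper, M. Culler, H. Gillet, D. D. Long, P. B. Shalen. Plane curves associated to character varieties of $3$-manifolds. {\em Invent. Math.} 118 (1994), 47--84.

\bibitem{GS} P. Gille, T. Szamuely. Central Simple Algebras and Galois Cohomology. Cambridge University Press (2006).

\bibitem{HL} D. Huybrechts, M. Lehn. The Geometry of Moduli Spaces of Sheaves. Aspects of Math. E31, Vieweg (1997).

\bibitem{IM} A. Iliev, L. Manivel. Prime Fano threefolds and integrable systems. arXiv:math/0606211.

\bibitem{Je} J. Jelisiejew. Pathologies on the Hilbert scheme of points. {\em Invent. Math.} 220 (2020), 581--610.

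\bibitem{Kn} S. L. Kleiman. Geometry on Grassmannians and applications to splitting bundles and smoothing cycles. {\em Publ. Math. IH\'ES} 36 (1969), 281--297.

\bibitem{Kl0} J. O. Kleppe. The Hilbert scheme of space curves of small diameter. {\em Ann. Inst. Fourier} 56 (2006), 1297--1335.

\bibitem{Kl} J. O. Kleppe. Moduli spaces of reflexive sheaves of rank 2. {\em Canad. J. Math.} 62 (2010), 1131--1154. Theorem numbers refer to the arXiv version of 2008.

\bibitem{KM} F. Knudsen, D. Mumford. The projectivity of the moduli space of stable curves I: Preliminaries on ``det'' and ``Div''. {\em Math. Scand.} 39 (1976), 19--55.

\bibitem{MN} S. Mukai, H. Nasu. Obstructions to deforming curves on a $3$-fold, I: A generalization of Mumford's example and an application to Hom schemes. {\em J. Algebraic Geom.} 18 (2009), 691--709.

\bibitem{Mu} D. Mumford. Further pathologies in algebraic geometry. {\em Amer. J. Math.} 84 (1962), 642--648.

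\bibitem{Na} H. Nasu. Obstructions to deforming space curves lying on a complete intersection of quadrics. arXiv:2610.30962.

\bibitem{Ri} D. S. Rim. Formal deformation theory. SGA 7 I, exp. VI, {\em Lecture Notes in Math.} 288, Springer (1972).

\bibitem{Sc} M. Schlessinger. Functors of Artin rings. {\em Trans. Amer. Math. Soc.} 130 (1968), 208--222.

\bibitem{SVW} A. Schwarz, V. Vologodsky, J. Walcher. Framing the di-logarithm (over ${\mathbb Z}$). arXiv:1306.4298.

\bibitem{Su} A. A. Suslin. Reciprocity laws and the stable rank of polynomial rings. {\em Math. USSR Izv.} 15 (1980), 589--623.

\bibitem{Va} R. Vakil. Murphy's law in algebraic geometry: badly-behaved deformation spaces. {\em Invent. Math.} 164 (2006), 569--590.

\bibitem{Zd} M. Zdanowicz. Liftability of singularities and their Frobenius morphism modulo $p^2$. {\em Int. Math. Res. Not.} (2018), no.~14, 4513--4577.

\end{thebibliography}
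\end{document}
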